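# Which convex sets are numerical ranges on a separable Hilbert space?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the numerical ranges of bounded operators on a separable Hilbert space. A bounded convex set is such a numerical range exactly when it is $F_\sigma$ and its support function satisfies the operator Jensen inequality up to a constant on countably many pieces. Up to a null set of directions, the second condition reduces to an explicit scalar condition. For positively curved $C^2$ bodies, Dini continuity of the curvature is the sharp threshold. Some strictly convex compact sets with $C^\infty$ boundary are not numerical ranges.

## 1. Introduction

The numerical range $W(T)=\{\langle Tx,x\rangle:\|x\|=1\}$ of a bounded operator is bounded and convex. Call a set *attainable* if it equals $W(T)$ for an operator $T$ on a separable complex Hilbert space. Which sets are attainable?

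### Previous results

Without separability, every nonempty bounded convex set occurs (Pollack [Po]). For matrices, Helton and Spitkovsky [HS] gave a complete algebraic answer, building on work of Kippenhahn, Helton–Vinnikov and Henrion. For separable spaces, the best results I know are the following.

- Radjabalipour and Radjavi [RR] stated the problem in 1975. They proved that a bounded convex set $G$ is attainable if $G\setminus\operatorname{int}G$ is a countable union of points and conic arcs.
- Agler [Ag] proved that attainable sets are Borel.
- Narcowich [Na] proved that $\partial W(T)$ is piecewise analytic away from the essential numerical range; see also [LS].

The problem is recorded as open in [SV]. In 2026, Müller and Tomilov [MT] still describe the topological properties of $W(T)$ as not well understood.

### New results

Intervals are attained by diagonal operators. So let $G\subset\mathbb C$ be bounded and convex with nonempty interior, and let $K=\overline G$. Put
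$$f(u)=f_G(u)=\max_{z\in K}(\operatorname{Re}z+u\operatorname{Im}z),\qquad \ell_u(z)=f(u)-\operatorname{Re}z-u\operatorname{Im}z\qquad(u\in\mathbb R).$$
The function $f$ is convex and Lipschitz. If it is differentiable at $t$, the line $\ell_t=0$ meets $K$ only at
$$z(t)=f(t)-tf'(t)+if'(t).$$
Call such a $t$ *regular* if $z(t)$ has only one supporting line, or equivalently if $\ell_u(z(t))>0$ for all $u\ne t$. Let
$$E(G)=\{t\text{ regular}: z(t)\in G\}.$$
The left side of $G$ is described in the same way by $f_{-G}$ and $E(-G)$.

For a Hermitian matrix $Y$ with upper left principal block $Y_{11}$, consider the *Jensen defect*
$$\Delta=f(Y)_{11}-f(Y_{11}).$$
Write $\Delta_\pm$ for its positive and negative parts. By Davis's theorem [Da], operator convexity means that $\Delta_-$ always vanishes.

**Definition.** A set $F$ of differentiability points of $f$ is a *Jensen set* if there is $C<\infty$ such that
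$$\|\Delta_-\|\le C\|\Delta_+\|$$
for all Hermitian block matrices $Y$, of all sizes, with $\operatorname{spec}Y_{11}\subset F$.

**Theorem A.** *The set $G$ is attainable if and only if $G$ is $F_\sigma$ and, for both signs, $E(\pm G)$ is a countable union of Jensen sets of $f_{\pm G}$.*

Like operator convexity, this criterion involves matrices of all sizes. Up to null sets it has a scalar form. Put
$$\nabla_h^3f(y)=f(y+\tfrac{3h}2)-3f(y+\tfrac h2)+3f(y-\tfrac h2)-f(y-\tfrac{3h}2),$$
$$D_f(t)=\int_0^1\!\!\int_{\mathbb R}\frac{|\nabla_h^3f(y)|}{h^2\,(h+|y-t|)^2}\,dy\,dh .$$
Let $\mathcal D(f)$ be the set of $t$ at which $D_f(t)<\infty$ and $f$ has a second-order Taylor expansion with $f''(t)>0$. These points are regular.

**Theorem B.**

(a) *$\mathcal D(f)$ is a countable union of Jensen sets. In particular, $G$ is attainable if it is $F_\sigma$ and both sets $E(\pm G)\setminus\mathcal D(f_{\pm G})$ are countable. Moreover, some attainable set with closure $K$ contains $z(\mathcal D(f))$.*

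(b) *If $G$ is attainable, then almost every point of $E(G)$ lies in $\mathcal D(f)$.*

**Theorem C.** *Let $\omega$ be a concave modulus of continuity.*

(a) *Suppose $\int_0^1\omega(r)\,dr/r<\infty$. Let $\partial K$ be $C^2$, with curvature that has modulus of continuity $O(\omega)$ and at most countably many zeros. Then a convex set with closure $K$ is attainable if and only if it is $F_\sigma$.*

(b) *If $\int_0^1\omega(r)\,dr/r=\infty$, there is a non-attainable compact convex set with $C^2$ boundary whose curvature is positive and has modulus of continuity $O(\omega)$.*

(c) *There is a non-attainable, strictly convex compact set with $C^\infty$ boundary.*

### Method and credits

The starting point is the idea of Spitkovsky and Weis [SW]. They view the support function as the ground state energy of a linear pencil, and the regular exposed points as expectation values in ground states. The smoothness of the boundary is then governed by how coherently the ground states can be chosen. For matrices, that coherence comes from Rellich's analytic eigenvectors. Here it comes from separability alone, and we also run the argument backwards, building the operator from its ground states.

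The matrices in Lemma 2 are Kraus's [Kr]. The integral $D_f$ is modelled on conditions for operator Lipschitz functions due to Peller [Pe] and Arazy–Barton–Friedman [ABF]. Section 5 uses the Marcinkiewicz splitting method [St]. I know [Ag] only through later accounts. I claim no novelty for the necessity of the $F_\sigma$ condition, for the elementary identity (2) below, or for the special case of the disc.

## 2. Ground states and positive kernels

A *kernel* is a real symmetric function on a set $F\times F$. We write $\succeq$ for the positive semidefinite order. Products of kernels are pointwise, and they preserve positivity by Schur's theorem.

Square brackets denote divided differences, with $f[t,t]=f'(t)$. For differentiability points $s,t$, define the kernel
$$L_u(s,t)=f(u)-f(s)-f[s,t](u-s).$$
For $u\neq s,t$ it equals $(u-s)(u-t)f[s,t,u]$. We will also use the immediate fact that
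$$\ell_v(z)\ge0\ \text{ for all }v\ \text{ and }\ \ell_u(z)=0\quad\Longrightarrow\quad \operatorname{Im}z\in[f'_-(u),f'_+(u)].\tag{1}$$

For $T=A+iB$ with $A,B$ self-adjoint, put $P(u)=f(u)-A-uB$. If $W(T)\subset K$, then $P(u)\ge0$. In that case, for regular $t$, we have $z(t)\in W(T)$ if and only if $\ker P(t)\neq0$.

**Lemma 1.** *Let $T$ act on a separable space, let $W(T)\subset K$, and let $0<\varepsilon<1$. Then $\{t:\ker P(t)\ne0\}$ is a countable union of compact sets $F$, each admitting a unit vector $e$ and a Borel map $F\ni t\mapsto x_t\in\ker P(t)$ with*
$$\langle x_t,e\rangle=1,\qquad\|x_t-e\|^2\le\varepsilon .$$
*At differentiability points $s,t\in F$,*
$$\langle P(u)x_s,x_t\rangle=L_u(s,t)\langle x_s,x_t\rangle\qquad(u\in\mathbb R).\tag{2}$$

*Proof.* The projection $\Pi_t$ onto $\ker P(t)$ is the decreasing strong limit of $\exp(-nP(t))$. Hence $t\mapsto\Pi_te$ is Borel and $t\mapsto\|\Pi_te\|^2$ is upper semicontinuous. Take
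$$F=\{|t|\le m:\|\Pi_te\|^2\ge(1+\varepsilon)^{-1}\},\qquad x_t=\Pi_te/\|\Pi_te\|^2,$$
where $m\in\mathbb N$ and $e$ runs through a countable dense subset of the unit sphere.

The affine function $u\mapsto\langle(A+uB)x_s,x_t\rangle$ agrees with $f(u)\langle x_s,x_t\rangle$ at $u=s$ and at $u=t$. This gives (2) for $s\ne t$. For $s=t$, use (1). ∎

The kernel $k(s,t)=\operatorname{Re}\langle x_s,x_t\rangle$ thus has the form $1+N$ with $N\succeq0$ and $N(t,t)\le\varepsilon$, and $kL_u\succeq0$ for all $u$. In particular,
$$(1-\varepsilon)^2L_u(s,t)^2\le(1+\varepsilon)^2L_u(s,s)L_u(t,t).\tag{3}$$

**Lemma 2.** *A set $F$ of differentiability points is a Jensen set with constant $C$ if and only if there is a kernel $N\succeq0$ on $F$ with $N(t,t)\le C$ and $(1+N)L_u\succeq0$ for all $u\in\mathbb R$.*

*Proof.* Suppose $N$ exists. Let $p_s$ be the spectral projections of $Y_{11}$, and let $M_u\ge0$ be the upper left blocks of the spectral projections of $Y$. Since $\sum M_u=I$ and $\sum uM_u=Y_{11}$,
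$$p_s\Delta p_t=\sum_uL_u(s,t)\,p_sM_up_t .$$
For any kernel $\kappa\succeq 0$, the map $\Phi_\kappa(Z)=\sum\kappa(s,t)p_sZp_t$ is positive. Therefore
$$\Delta+\Phi_N(\Delta)=\sum_u\Phi_{(1+N)L_u}(M_u)\ge0.$$
As $\Phi_N(I)\le CI$, we obtain $\Delta\ge-C\|\Delta_+\|I$.

Conversely, let $F$ be a Jensen set. By Tychonoff's theorem it suffices to treat $F=\{t_1,\dots,t_n\}$. Let $\mathcal R$ be the convex cone of matrices
$$R_{ij}=\sum_{k=1}^m f[t_i,t_j,u_k]\,c_{ik}c_{jk}\qquad(m\in\mathbb N,\ u_k\notin F,\ c_{ik}\in\mathbb R).$$
Given such an $R$, put
$$Y=\begin{pmatrix}\operatorname{diag}(t_i)&\tau c\\ \tau c^{\mathsf T}&\operatorname{diag}(u_k)\end{pmatrix}.$$
We claim that $\Delta=\tau^2R+o(\tau^2)$ as $\tau\to0$.

For a polynomial in place of $f$, this follows by expanding the powers of $Y$. Choose a polynomial $q$ that matches $f$ and $f'$ at each $t_i$, and matches $f$ at each $u_k$. The eigenvalues of $Y$ near $t_i$ are $t_i+O(\tau^2)$, so $f-q$ is $o(\tau^2)$ at them. At the other eigenvalues $f-q$ is $o(1)$, and the first blocks of the corresponding unit eigenvectors are $O(\tau)$. Hence $(f-q)(Y)_{11}=o(\tau^2)$, which proves the claim.

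It follows that $\|R_-\|\le C\|R_+\|$ on $\overline{\mathcal R}$. This cone is invariant under $R\mapsto D^{-1/2}RD^{-1/2}$ for positive definite diagonal $D$. Consequently $R\le D$ implies $R\ge-CD$, and so $\sum_{ij}R_{ij}\ge-C\operatorname{tr}D$.

Let $\mathcal N=\{N\succeq0:N_{ii}\le C\}$. Semidefinite programming duality gives
$$\max_{N\in\mathcal N}\sum_{ij} N_{ij}R_{ij}=C\inf\{\operatorname{tr}D: D\text{ diagonal},\ D>0,\ D\ge R\}.$$
Thus $\max_{N\in\mathcal N}\sum(1+N_{ij})R_{ij}\ge0$ for every $R\in\overline{\mathcal R}$. By the separation theorem, the compact convex set $1+\mathcal N$ meets the dual cone of $\mathcal R$. A point of the intersection satisfies $(1+N)L_u\succeq0$ for $u\notin F$, and then for all $u$ by continuity. ∎

## 3. Proof of Theorem A

A planar convex body has only countably many corners and maximal boundary segments. Hence there is a countable set $S_0\subset G$ such that
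$$G=\operatorname{conv}S_0\ \cup\ z_G(E(G))\ \cup\ \big(-z_{-G}(E(-G))\big).\tag{4}$$

### Necessity

Let $G=W(T)$. By Lemmas 1 and 2, $E(G)$ is the union of the countably many Jensen sets $E(G)\cap F$. The same argument applies to $-T$.

To prove that $G$ is $F_\sigma$, it suffices by (4) to show that the closure of each $z(E(G)\cap F)$ lies in $G$. Let $z(t_j)\to w$ with $t_j\in E(G)\cap F$. We may assume that $t_j\to t$ strictly monotonically and that $x_{t_j}\to x$ weakly. Then $\langle x,e\rangle=1$, $P(t)x=0$ and $\ell_t(w)=0$.

From $\langle(P(t_j)-P(t))x_{t_j},x\rangle=0$ we get
$$\langle Bx_{t_j},x\rangle=f[t_j,t]\langle x_{t_j},x\rangle.$$
Since $\lim f[t_j,t]=\lim f'(t_j)=\operatorname{Im}w$, it follows that $w=\langle Tx,x\rangle/\|x\|^2\in G$.

### Sufficiency

**Proposition 3.** *Let $t_0$ be regular. There is $\delta>0$ such that, for every nonempty Jensen set $F\subset[t_0-\delta,t_0+\delta]$ of regular points, some operator $T$ on a separable space satisfies*
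$$z(F)\subset W(T)\subset\operatorname{int}K\cup\operatorname{conv}\overline{z(F)}.$$

This implies sufficiency, as follows. Write $G$ as a countable union of compact sets. By Lindelöf's theorem, $E(G)$ is then a countable union of sets $F$ to which the proposition applies and for which $\overline{z(F)}\subset G$. Do the same for $-G$, and negate the operators obtained there.

Take the direct sum of all these operators and of the diagonal operator with entries $S_0$. Its numerical range contains $G$ by (4). It is contained in $G$ because bounded convex planar sets are closed under countable convex combinations (see [Po]).

*Proof of Proposition 3.* Let $\Lambda=\max_K|\operatorname{Im}z|$, which is the Lipschitz constant of $f$. By (1), the compact convex sets
$$\Omega_\delta=\{z:\ell_u(z)\ge0\text{ for all }u,\ \ \ell_{t_0}(z)\le4\Lambda\delta\}$$
shrink to $\{z(t_0)\}$ as $\delta\to0$. Since $t_0$ is regular, $z(t_0)$ strictly satisfies every support inequality of $K$ whose outer unit normal lies in the closed left half-plane. By compactness, we can fix $\delta$ so that every point of $\Omega_\delta$ does too. Then $\Omega_\delta\subset K$, and each point of $\Omega_\delta\cap\partial K$ lies on some line $\ell_u=0$.

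Let $S$ be a countable dense subset of $F$.

**Step 1: an auxiliary space.** Let $u_1,u_2,\dots$ be the points where $f$ is not differentiable. For $t\in S$ put
$$\sigma(t)=t/\delta+\sum_n2^{-n}f[t,u_n].$$
This function is bounded, and each summand is nondecreasing in $t$.

Equip the Sobolev space $H^1(\mathbb R)$ with the squared norm $\frac12\int(|g|^2+|g'|^2)$. Let $y_t$ be its reproducing kernel at $\sigma(t)$, so that $\langle y_s,y_t\rangle=e^{-|\sigma(s)-\sigma(t)|}$. Let $H'$ be the closed span of the $y_t$. Some Sobolev function equals $1$ on $\sigma(S)$, so there is $e'\in H'$ with $\langle y_t,e'\rangle=1$ for all $t\in S$.

Call a function $\phi$ on $S$ *admissible* if it is a Lipschitz function of $\sigma$. Multiplication by a bounded Lipschitz function $\psi$ has norm at most $\|\psi\|_\infty+\operatorname{Lip}\psi$ on $H^1(\mathbb R)$. Extending $\phi$ to $\mathbb R$ and taking adjoints, we obtain a bounded operator $Z_\phi$ on $H'$ with
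$$Z_\phi y_t=\phi(t)y_t.$$
Its spectrum lies in $\overline{\phi(S)}$, because $1/(\phi-\lambda)$ is admissible for every other $\lambda$.

The functions $t-t_0$ and $f-f(t_0)$ are admissible, with
$$\|Z_{t-t_0}\|\le2\delta,\qquad\|Z_{f-f(t_0)}\|\le2\Lambda\delta.$$
The function $f[\cdot,u]$ is admissible if $u\notin\overline F$ or if $u$ is one of the $u_n$.

**Step 2: an operator with the required ground states.** Take $k=1+N$ from Lemma 2. Let $H_0$ be a Hilbert space spanned by vectors $v_t$, $t\in S$, with Gram matrix $k$. These vectors are bounded. Since $k\succeq1$, some $e_0\in H_0$ satisfies $\langle v_t,e_0\rangle=1$ for all $t$.

Divide $kL_u\succeq0$ by $|u|$ and let $u\to\pm\infty$. This gives $\pm k(s,t)f[s,t]\preceq\Lambda k(s,t)$. So there is a self-adjoint operator $B_0$ with
$$\|B_0\|\le\Lambda,\qquad \langle B_0v_s,v_t\rangle=f[s,t]k(s,t).$$

Let $H$ be the closed span of the vectors $x_t=v_t\otimes y_t$. Let $B$ and $A$ be the compressions to $H$ of $B_0\otimes I$ and $I\otimes Z_f-B_0\otimes Z_{\mathrm{id}}$, respectively. Then
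$$\langle Ax_s,x_t\rangle=(f(s)-sf[s,t])\langle x_s,x_t\rangle .$$
This expression is real and symmetric, so $A$ is self-adjoint.

Identity (2) now holds on $S$. It gives $P(u)\ge0$ for all $u$, and $P(t)x_t=0$. Also, $P(t_0)$ is the compression of $B_0\otimes Z_{t-t_0}-I\otimes Z_{f-f(t_0)}$, so $\|P(t_0)\|\le4\Lambda\delta$. Hence $W(A+iB)\subset\Omega_\delta$.

**Step 3: removing unwanted boundary points.** Let $M\subset H\otimes H'$ be the closed span of the vectors $x_t\otimes y_t$, $t\in S$. Let $T$ be the compression of $(A+iB)\otimes I$ to $M$. Then $W(T)\subset\Omega_\delta$.

Given $t\in F$, choose $t_j\to t$ in $S$ such that $x_{t_j}\otimes y_{t_j}$ converges weakly. The limit lies in $M$, is annihilated by $P(t)\otimes I$, and has inner product $1$ with $e_0\otimes e'\otimes e'$. Hence $z(t)\in W(T)$.

Now let $\xi\in M$ be a unit vector with $w=\langle T\xi,\xi\rangle\in\partial K$, and choose $u$ with $\ell_u(w)=0$. If $u\in\overline F$ and $f$ is differentiable at $u$, then $w=z(u)\in\overline{z(F)}$.

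Otherwise $\phi=f[\cdot,u]$ is admissible. Let $\Pi$ be the projection onto $H_u=\ker P(u)$, and let $B_u$ be the compression of $B$ to $H_u$. From $\Pi(P(u)-P(t))x_t=0$ we get $\Pi Bx_t=\phi(t)\Pi x_t$. Thus $\Pi B\otimes I=\Pi\otimes Z_\phi$ on $M$. Since $\xi\in H_u\otimes H'$,
$$(B_u\otimes I)\xi=(I\otimes Z_\phi)\xi .$$

The difference of two commuting operators with disjoint spectra is invertible. Apply this on the spectral subspaces of $B_u\otimes I$ for compact sets disjoint from $\overline{\phi(S)}$. Together with (1), it shows that the spectral measure of $B_u\otimes I$ at $\xi$ is carried by
$$\overline{\phi(S)}\cap[f'_-(u),f'_+(u)].$$
By convexity of $f$, this set is contained in $\{f'_-(u),f'_+(u)\}$. So $w$ is a convex combination of points $w_b=f(u)-ub+ib$, where $b\in\overline{\phi(S)}$ is an eigenvalue of $B_u$.

It remains to show that each such $w_b$ lies in $\overline{z(F)}$. Write $b=\lim\phi(t_j)$, where $t_j\in S$ converges monotonically to some $t$. If $t=u$, then $f'(t_j)\to b$, so $z(t_j)\to w_b$ as required.

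Suppose $t\neq u$. Then $b=f[t,u]$, so $\ell_t(w_b)=\ell_u(w_b)=0$ and $w_b$ is a corner of $K$. A unit eigenvector $v$ of $B_u$ for $b$ has $\langle(A+iB)v,v\rangle=w_b$, and hence $P(t)v=P(u)v=0$. So $v$ is a joint eigenvector of $A$ and $B$, and $P(s)v=\ell_s(w_b)v$ for all $s$. For $s\in S$, regularity gives $\ell_s(w_b)\ne0$, so $v\perp x_s$. This is impossible, because the $x_s$ span $H$. ∎

## 4. Proof of Theorem B(a)

For a function or measure $\theta$, write $\theta_r$ for its mass-preserving dilation by $r$. We use Calderón's reproducing formula in the following form.

**Lemma 4.** *Let $\theta\ne0$ be a compactly supported real measure of total mass zero. There are real $\rho,\psi\in C_c^\infty(\mathbb R)$ with $\int\rho=1$, $\int\psi=0$ and*
$$\rho_\tau-\rho_\eta=\int_\tau^\eta\theta_r*\psi_r\,\frac{dr}r\qquad(0<\tau<\eta).$$

*Proof.* Let $\check\theta$ be the reflection of $\theta$, and let $\chi$ be an even bump function. Put $\psi=c\,\check\theta*\chi*\chi$ with $c>0$. Then $\Psi=\theta*\psi$ is even and nonzero, has mean zero, and satisfies $\widehat\Psi\ge0$. The function
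$$\rho(v)=v^{-1}\int_0^v\Psi=\int_1^\infty\Psi_r(v)\,\frac{dr}r$$
belongs to $C_c^\infty$ and satisfies the formula. Its integral is $\int_0^\infty\widehat\Psi(r)\,dr/r>0$, which we normalize by choosing $c$. ∎

**Lemma 5.** *For real $\psi\in C_c^\infty(-R,R)$ there is a continuous kernel $N\succeq0$ on $\mathbb R$ such that $\pm\psi[s,t,u]\preceq N(s,t)$ for all $u$, and*
$$N(t,t)\le C_R\|\psi\|_{C^4}(1+|t|)^{-2}.$$

*Proof.* Extend $\psi$ to $\mathbb C$ by $\chi(\beta)\sum_{j\le3}\psi^{(j)}(\alpha)(i\beta)^j/j!$ at $\zeta=\alpha+i\beta$, where $\chi$ is a cutoff equal to $1$ near $0$. This is the usual almost analytic extension. The Cauchy–Pompeiu formula gives $\psi(t)=\int(\zeta-t)^{-1}d\nu(\zeta)$, where $\nu$ has compact support and density $O(\|\psi\|_{C^4}|\operatorname{Im}\zeta|^3)$. Then
$$\psi[s,t,u]=\int\frac{d\nu(\zeta)}{(\zeta-s)(\zeta-t)(\zeta-u)},$$
and we may take
$$N(s,t)=\operatorname{Re}\int\frac{d|\nu|(\zeta)}{(\zeta-s)(\bar\zeta-t)\,|\operatorname{Im}\zeta|}.\qquad∎$$

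Apply Lemma 4 to the measure $\theta$ for which $f*\theta_h=\nabla_h^3f$. This gives
$$(f*\rho_\tau-f*\rho_\eta)(u)=\int_\tau^\eta\!\!\int\nabla_h^3f(y)\,\psi\Big(\frac{u-y}h\Big)\frac{dy\,dh}{h^2}.$$
Let $D^\eta$ be the part of the integral $D_f$ with $h<\eta$. Take second divided differences, apply Lemma 5, and let $\tau\to0$. We obtain a kernel $N^\eta\succeq0$ on $\mathcal D(f)$ such that
$$\pm(f-f*\rho_\eta)[s,t,u]\preceq N^\eta(s,t),\qquad N^\eta(t,t)\le C_1D^\eta(t),\tag{5}$$
on every finite subset not containing $u$. The limit is valid for $s=t$ too, because $(f*\rho_\tau)'(t)\to f'(t)$.

For $t\in\mathcal D(f)$ we have $D^\eta(t)\to0$ and $(f*\rho_\eta)''(t)\to f''(t)>0$ as $\eta\to0$. So $\mathcal D(f)$ is the union of the sets
$$F_\eta=\{t\in\mathcal D(f):10\,C_1D^\eta(t)<(f*\rho_\eta)''(t)\},\qquad\eta=1,\tfrac12,\tfrac13,\dots$$
It suffices to show that each $t_0\in F_\eta$ has a relative neighbourhood in $F_\eta$ that is a Jensen set. After translating and subtracting an affine function, assume $t_0=0$ and $f(0)=f'(0)=0$. Put $a=\frac12(f*\rho_\eta)''(0)>0$.

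**Small $u$.** On $[-r,r]$, the difference between $f*\rho_\eta$ and its quadratic Taylor polynomial has the form $r^3\psi^r(u/r)$. Here $\psi^r\in C_c^\infty(-2,2)$ stays bounded in $C^4$ as $r\to0$. Fix a small $r$. By Lemma 5 and (5), there is a kernel $N_1\succeq0$ on $F_\eta\cap[-r,r]$, with diagonal at most $1/2$, such that
$$\pm\big(L_u(s,t)-a(u-s)(u-t)\big)\preceq a(u-s)(u-t)N_1(s,t)\qquad(|u|\le r).\tag{6}$$
The restriction on $u$ in (5) has been removed by continuity. Put $k_1=(1-N_1)^{-1}=\sum_{j\ge0}N_1^j$. Then
$$k_1L_u\succeq a(u-s)(u-t)\succeq0\qquad(|u|\le r).$$

**Large $u$.** Restrict to $F_\eta\cap[-\delta,\delta]$ with $\delta\le r$. Call a kernel $g$ *$\lambda$-small* if $\pm g\preceq N$ for some $N$ with diagonal at most $\lambda$. By (6), $L_0$ and $L_\delta$ are $O(\delta^2)$-small. We have
$$L_u(s,t)=f(u)+L_0(s,t)-uf[s,t].$$
Taking $u=\delta$ and using $f(\delta)=O(\delta^2)$ shows that $f[s,t]$ is $O(\delta)$-small.

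By convexity, $f(u)\ge c(1+|u|)$ for $|u|\ge r$, with $c>0$. So for small $\delta$ there is a kernel $N_2\succeq0$, with diagonal at most $1/2$, such that
$$L_u\succeq f(u)(1-N_2)\qquad(|u|\ge r).$$
Thus $k_2=(1-N_2)^{-1}$ satisfies $k_2L_u\succeq0$ for these $u$.

The kernel $k_1k_2$ has the form $1+N$ required by Lemma 2. This proves the first assertion of B(a). The second follows from Theorem A, since singletons are Jensen sets. For the third, take the direct sum of the operators given by Proposition 3 and a diagonal operator with entries dense in $K$. ∎

## 5. Proof of Theorem B(b)

Take $F$ and $x_t$ from Lemma 1, where $\varepsilon$ is a small absolute constant chosen in Step 3. Delete from $F$ the countably many points where $f$ is not differentiable. Put $x_t=0$ for $t\notin F$, and let $k(s,t)=\operatorname{Re}\langle x_s,x_t\rangle$.

If $s\ne t$ are regular points of $F$, then $L_u(s,t)/(u-t)\to f'(t)-f[s,t]\ne0$ as $u\to t$. By (3),
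$$\liminf_{u\to t}L_u(t,t)/(u-t)^2>0.$$
Convex functions have second-order Taylor expansions almost everywhere. So $f''(t)>0$ at almost every regular $t\in F$. It remains to prove that $D_f<\infty$ almost everywhere on $F$.

**Step 1: splitting $f$.** The measure $\mu=f''$ is finite and positive. By Lebesgue differentiation, $F$ is, up to a null set, a countable union of compact sets $F'$ with the following property. There are $M<\infty$ and $h_0\in(0,1)$ such that, for all $t\in F'$,
$$\mu([t-h,t+h])\le Mh\quad(h>0),\qquad|[t-2h,t+2h]\setminus F|\le\varepsilon^4h\quad(h\le h_0).$$
Fix such an $F'$, and put $d(y)=\operatorname{dist}(y,F')$.

Choose $\tilde f$ so that $\tilde f'$ is continuous, equals $f'$ on $F'$, is affine on each bounded gap of $F'$, and is constant on the two unbounded gaps. Then $g=\tilde f''$ has compact support and satisfies $0\le g\le M$. The remainder $\varphi=f-\tilde f$ satisfies $|\varphi'|\le Md$, and $\varphi''$ is a finite measure.

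We will use the following consequence of Fubini's theorem twice:
$$\int_0^1\!\!\int_{d(y)\le3h}\int_{|v-y|\le2h}d(v)\,dv\,dy\,\frac{dh}{h^3}\le4\int_{0<d(v)\le5}d(v)\int_{d(v)/5}^\infty\frac{dh}{h^2}\,dv<\infty.\tag{7}$$

**Step 2: estimates for divided differences.** For $Q=[y-h,y+h]$, let $\mathbb E$ denote the average over $(s,t,u)\in Q^3$. Let $\|\cdot\|_Q$ be the corresponding $L^{4/3}$ norm. For locally Lipschitz $p$,
$$\|p[s,t,u]\|_Q\le Ch^{-2}\int_Q|p'|.\tag{8}$$
To see this, scale to $h=1$ and assume $s<t<u$. Then
$$|p[s,t,u]|\le\int|p'(v)|\left(\frac{1_{s<v<t}}{(t-s)(u-s)}+\frac{1_{t<v<u}}{(u-t)(u-s)}\right)dv .$$
The $4/3$ power of either fraction has integral over $s<t<u$ at most $3\int_0^2\lambda^{-2/3}d\lambda$, uniformly in $v$. Minkowski's inequality now gives (8).

Define the seminorm
$$V_h(p)=\int_{\mathbb R}\big\|p[s,t,u]-\mathbb E\,p[s,t,u]\big\|_Q\,dy+h^{-2}\|\nabla_h^3p\|_1 .$$
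It depends only on $p''$, and
$$V_h(p)\le C\min\big(h^{-1}\|p'\|_1,\ \|p''\|_1,\ h\|p'''\|_1\big).\tag{9}$$
For the integral term, the first two bounds follow from (8), subtracting an affine function on $Q$ for the second. The third holds because $p[s,t,u]$ oscillates by at most $\int_Q|p'''|$ on $Q^3$. For the difference term all three bounds are standard.

Put $c(s)=\operatorname{sign}(s-y)$. The Peano kernel formula for divided differences gives a fixed even function $\theta\in L^1$, supported in $[-1,1]$, such that
$$\mathbb E\,c(s)c(t)p[s,t,u]=(p''*\theta_h)(y).$$
Testing with $p(v)=v^2$ shows that $\int\theta=0$. Testing with $p(v)=v^4$ and $Q=[-1,1]$ gives the value $1/4$, so $\theta\ne0$.

The function $b(r)=\|g*\theta_r\|_1$ is bounded. By Lemma 4, with convergence in $L^1$,
$$g=g*\rho+\int_0^1g*\theta_r*\psi_r\,\frac{dr}r .$$
Since $\psi$ has a compactly supported primitive, $g*\theta_r*\psi_r=p''$ for some $p$ with $\|p'\|_1\le Crb(r)$ and $\|p'''\|_1\le Cb(r)/r$. Hence (9) yields
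$$V_h(\tilde f)\le C\|g\|_1h+C_0\,\mathcal Kb(h),\qquad\mathcal Kb(h)=\int_0^1\min\Big(\frac hr,\frac rh\Big)b(r)\frac{dr}r.\tag{10}$$
The constant $C_0$ is absolute. The positive operator $\mathcal K$ has norm at most $2$ on both $L^\infty(0,1)$ and $L^1((0,1),dh/h)$.

**Step 3: using positivity.** For fixed $u$, identity (2) gives
$$k(s,t)f[s,t,u]=\operatorname{Re}\langle w_s,w_t\rangle,\qquad w_s=P(u)^{1/2}x_s/(u-s).$$
Here $\|w_s\|\le C|u-s|^{-1/2}$, so $w_s$ is integrable over $Q$. Therefore
$$\mathbb E\,c(s)c(t)k(s,t)f[s,t,u]\ge0.\tag{11}$$

Suppose $h\le h_0$ and $d(y)\le h$. We have $|k-1|\le\varepsilon$ on $F\times F$ and $|Q\setminus F|\le\varepsilon^4h$. Hence $(\mathbb E|k-1|^4)^{1/4}\le2\varepsilon$. Put $a=\mathbb E\tilde f[s,t,u]\in[0,M]$, and write
$$kf[s,t,u]=ak+(\tilde f[s,t,u]-a)+(k-1)(\tilde f[s,t,u]-a)+k\varphi[s,t,u].$$
Insert this in (11). Hölder's inequality and (8) give
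$$-(g*\theta_h)(y)\le M\|\mathbb E\,c(s)x_s\|^2+2\varepsilon\|\tilde f[s,t,u]-a\|_Q+CMh^{-2}\int_Qd .\tag{12}$$

The first term on the right is integrable against $dy\,dh/h$ by Plancherel's theorem. Indeed, $t\mapsto x_t$ is square integrable, and the relevant Fourier multiplier has modulus $(1-\cos h\xi)/|h\xi|$. The last term is integrable over the region $d(y)\le h$ by (7).

If $d(y)>h$, then $g$ is constant on $Q$, so $(g*\theta_h)(y)=0$. Since $g*\theta_h$ has mean zero, $b(h)$ is twice the integral of its negative part. Integrating (12) in $y$ and using (10), we obtain
$$b\le b_0+4\varepsilon C_0\,\mathcal Kb\quad\text{on }(0,1),\qquad 0\le b_0\in L^1(dh/h).$$
The range $h_0<h<1$ has been absorbed into $b_0$.

Fix $\varepsilon$ with $8\varepsilon C_0<1$. Because $b$ is bounded, iteration gives $b\le\sum_j(4\varepsilon C_0\mathcal K)^jb_0$, so $b\in L^1(dh/h)$. By (10),
$$\int_{\mathbb R}D_{\tilde f}(t)\,dt=2\int_0^1\|\nabla_h^3\tilde f\|_1\frac{dh}{h^3}<\infty .$$

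**Step 4: the remainder.** Integrating first in $t$ gives
$$\int_{F'}D_\varphi(t)\,dt\le2\int_0^1\!\!\int\frac{|\nabla_h^3\varphi(y)|}{h^2(h+d(y))}\,dy\,dh .$$
On the region $d(y)\le3h$, use $|\nabla_h^3\varphi(y)|\le CM\int_{|v-y|\le2h}d(v)\,dv$. By (7), this region contributes a finite amount.

On the region $d(y)>3h$, use $|\nabla_h^3\varphi(y)|\le2h\,|\varphi''|([y-2h,y+2h])$. Every $v$ in this interval satisfies $h<d(v)<2d(y)$. So this region contributes at most
$$C\int_{d(v)>0}\frac1{d(v)}\int_0^{d(v)}dh\;d|\varphi''|(v)<\infty .$$
Thus $D_f\le D_{\tilde f}+D_\varphi<\infty$ almost everywhere on $F'$. ∎

## 6. Proof of Theorem C

**(a)** Suppose the curvature at $z(t)$ is positive. For $u$ near $t$, the number $f''(u)$ equals $(1+u^2)^{-3/2}$ times the radius of curvature at $z(u)$. So $f''(t)>0$, and $|\nabla_h^3f(y)|\le Ch^2\omega(h)$ when $h+|y-t|$ is small. This region contributes at most $C\int_0^1\omega(h)\,dh/h$ to $D_f(t)$.

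The remaining region contributes a finite amount, because $\|\nabla_h^3f\|_1\le2h^2f''(\mathbb R)$. Hence $t\in\mathcal D(f)$. The same argument applies to $-K$. Theorems A and B(a) now give the claim.

For (b) and (c), let $\mathcal C\subset[0,1]$ be the middle-thirds Cantor set.

**(b)** Put $\alpha_n=\kappa\,\omega(3^{-n})$ with $\kappa>0$, so that $\sum\alpha_n=\infty$. Choose $\chi\in C_c^\infty(-\frac12,\frac12)$ with $\chi(0)=1$. On $[-1,2]$ define
$$f(u)=u^2-\sum_{n\ge1}\ \sum_{|J|=3^{-n}}\alpha_n9^{-n}\chi\big(3^n(u-u_J)\big),$$
where $J$ runs over the gaps of $\mathcal C$ and $u_J$ is the midpoint of $J$. Then $f\in C^2$, and $f''\ge1$ for small $\kappa$. Concavity of $\omega$ shows that $f''$ has modulus of continuity $O(\omega)$.

Take a smooth, positively curved body whose boundary contains the arc $\{-t^2+2it:-1\le t\le2\}$, and replace this arc by $\{z(t):-1\le t\le2\}$. The resulting body $K$ has the stated regularity, and $f_K=f$ on $[-1,2]$.

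Suppose $K=W(T)$ on a separable space. By Baire's theorem, one of the sets $F$ of Lemma 1 contains $\mathcal C\cap I_0$ for some interval $I_0$ of the Cantor construction. For a construction interval $I\subset I_0$, let $\mathbb E_I$ denote the average over $I$ with respect to Cantor measure, and put $m_I=\mathbb E_Ix_s$.

Let $I_-$ and $I_+$ be the two children of $I$, of length $3^{-n}$, and let $u$ be the midpoint of the gap between them. On $\mathcal C$ we have $f(s)=s^2$ and $f'(s)=2s$. Hence, for $s,t\in\mathcal C$,
$$L_u(s,t)=(u-s)(u-t)-\alpha_n9^{-n}.$$
Put
$$\xi=\mathbb E_{I_+}\frac{x_s}{s-u}-\mathbb E_{I_-}\frac{x_s}{s-u}.$$
Then $\|\xi\|\ge\langle\xi,e\rangle\ge3^n$. By (2),
$$0\le\langle P(u)\xi,\xi\rangle=\|m_{I_+}-m_{I_-}\|^2-\alpha_n9^{-n}\|\xi\|^2 .$$
So $\|m_{I_+}-m_{I_-}\|^2\ge\alpha_n$. The parallelogram law gives
$$\tfrac12\big(\|m_{I_+}\|^2+\|m_{I_-}\|^2\big)\ge\|m_I\|^2+\alpha_n/4 .$$
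Summing over generations contradicts the bound $\|m_I\|^2\le1+\varepsilon$.

**(c)** Choose $\chi\in C^\infty(\mathbb R)$ that is positive on $(0,1)$, zero elsewhere, and symmetric about $1/2$, with
$$\int\chi=1,\qquad m:=\int_0^{1/2}y\chi(y)\,dy<\tfrac1{12}.$$
Let $\gamma\in C^\infty(\mathbb R)$ satisfy $\gamma''=0$ on $\mathcal C$, $\gamma''>0$ outside $[0,1]$, and
$$\gamma''(y)=e^{-1/|J|}\chi\big((y-a)/|J|\big)\quad\text{on each gap }J=(a,b).$$
Then $\gamma$ is strictly convex. Complete the arc $\{-\gamma(y)+iy:-1\le y\le2\}$ to the $C^\infty$ boundary of a strictly convex body $K$. On this arc, $z(\gamma'(y))=-\gamma(y)+iy$.

Suppose $K$ is attainable, and apply Lemma 1 with $\varepsilon=1/3$. By Baire's theorem, some $F$ contains both $s=\gamma'(a)$ and $t=\gamma'(b)$ for some gap $J=(a,b)$. Put $u=(s+t)/2$ and $\lambda=|J|^2e^{-1/|J|}$. Direct integration gives
$$L_u(s,s)=L_u(t,t)=\lambda m,\qquad L_u(s,t)=\lambda\big(m-\tfrac14\big).$$
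Inequality (3) then says $\frac14-m\le2m$, contradicting $m<\frac1{12}$. ∎
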